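# Finiteness in all degrees for Poisson varieties with finitely many symplectic leaves and their quantizations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Etingof and Schedler proved that an affine Poisson variety with finitely many symplectic leaves has finite-dimensional zeroth Poisson homology, and that its quantizations have finite-dimensional zeroth Hochschild homology. Under the same hypotheses we prove finite-dimensionality in every degree, for both homology and cohomology. The quantum statement is a special case of a more general theorem: all Ext and Tor groups between holonomic modules over a quantization of an arbitrary, possibly singular, affine Poisson scheme are finite-dimensional. We also give a counterexample to the Etingof–Schedler conjecture that Poisson traces are counted by the top cohomology of a symplectic resolution.

## 1. Introduction

### 1.1 Setting

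Let $k$ be an algebraically closed field of characteristic zero and $K=k((\hbar))$. A bar denotes reduction modulo $\hbar$. Unless qualified, "complete" and "torsion" refer to $\hbar$.

Let $Z$ be a Poisson algebra, not necessarily reduced, generated as an algebra by $z_1,\dots,z_m$. Put $X=\operatorname{Spec}Z$ and $\pi=(\{z_i,z_j\})_{i,j}$. Let $X_r\subset X$ be the locally closed set where $\pi$ has rank $r$. Then $X$ has finitely many symplectic leaves if and only if $\dim X_r\le r$ for all $r$. In that case the leaves are the connected components of the $X_r$ [ES2, §2.1].

Fix $d\ge1$ and an algebra $A_0$ that contains $Z$ in its centre and is a finite $Z$-module. A *quantization* of $X$ is an algebra $A$ of one of the following two kinds.

* **Filtered.** $A=\bigcup_{i\ge0}F_iA$ with $\operatorname{gr}A=A_0$, and $Z$ is a graded subalgebra. Each $z\in Z$ of degree $i$ has a lift $\tilde z\in F_iA$ with $[\tilde z,F_jA]\subset F_{i+j-d}A$. These commutators induce the bracket of $Z$.
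* **Formal.** $A=\mathcal A[\hbar^{-1}]$, where $\mathcal A$ is a complete torsion-free $k[[\hbar]]$-algebra with $\bar{\mathcal A}=A_0$. Each $z\in Z$ has a lift $\tilde z$ with $[\tilde z,\mathcal A]\subset\hbar^d\mathcal A$, and $\{z,w\}$ is the reduction of $\hbar^{-d}[\tilde z,\tilde w]$.

This includes the settings of [ES1, Theorem 1.4 and Remark 1.6]. Dimensions of vector spaces are taken over $k$ in the filtered case and over $K$ in the formal case.

Let $M$ be a finitely generated $A$-module. Its *associated variety* $V(M)\subset X$ is the support of $\operatorname{gr}M$ for a good filtration, or of $\bar{\mathcal M}$ for a finitely generated $\mathcal A$-lattice $\mathcal M\subset M$. We set $\dim\emptyset=-\infty$ and call $M$ *holonomic* if $2\dim(V(M)\cap X_r)\le r$ for all $r$. Modules that are holonomic in Losev's sense [Lo], meaning that $V(M)$ meets each leaf in an isotropic subvariety, satisfy this condition.

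### 1.2 Previous results

Suppose $X$ has finitely many leaves, and let $N$ be a coherent Poisson module. Etingof and Schedler [ES1, Theorems 1.1, 1.4, 3.1], extending [BEG], constructed a holonomic $D$-module $M(X,N)$. They proved that $HP_0(Z,N)=N/\{Z,N\}$ and $HH_0(A)=A/[A,A]$ are finite-dimensional. They proved the same for $N/\{\mathcal O_Y,N\}$ when $X\to Y$ is a finite morphism of affine varieties. The later generalization [ES2] to Lie algebras of vector fields also concerns coinvariants. Their Poisson–de Rham homology is finite-dimensional, but it generally differs from Poisson homology in positive degrees.

In higher degrees, the results I know require smoothness or special algebras.

* For symplectic manifolds there are Brylinski's computation [Br] and the constructibility theorem of Kashiwara and Schapira [KS, Theorem 7.2.3]. Pym and Schedler [PS] treat the Poisson cohomology of a class of smooth Poisson manifolds.
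* Hochschild (co)homology has been computed for particular families, such as certain quantum Hamiltonian reductions of finite global dimension [BDMN].
* Ext-finiteness for holonomic $D$-modules is classical. Bellamy, Etingof and Thompson [BET] prove it for Cherednik algebras under a genericity condition on the parameters. They explain that their earlier unconditional argument relied on a theorem of [Lo] whose proof has a gap.

### 1.3 New results

**Theorem A.** *Let $A$ be a quantization of an arbitrary $X$. Let $M,N$ be finitely generated $A$-modules such that*
$$\dim(V(M)\cap X_r)+\dim(V(N)\cap X_r)\le r\quad\text{for all }r.\tag{1}$$
*If both are left modules, then every $\operatorname{Ext}^i_A(M,N)$ is finite-dimensional. If $M$ is a right module and $N$ is a left module, then every $\operatorname{Tor}_i^A(M,N)$ is finite-dimensional. In particular, this holds whenever $M$ and $N$ are holonomic.*

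No smoothness, finite global dimension or finite length is assumed. The theorem covers all symplectic reflection algebras $H_{1,c}$ and all quantized affine symplectic singularities. It also covers Cherednik algebras of smooth affine varieties at all parameters.

The bound in (1) cannot be raised to $r+1$. To see this, take the first Weyl algebra with $M=A$ and $N=k[x]$.

Put $A^e=A\otimes A^{op}$ in the filtered case and $A^e=(\mathcal A\,\widehat\otimes_{k[[\hbar]]}\mathcal A^{op})[\hbar^{-1}]$ in the formal case. Set $HH_i(A,L)=\operatorname{Tor}_i^{A^e}(A,L)$ and $HH^i(A,L)=\operatorname{Ext}^i_{A^e}(A,L)$.

**Theorem B.** *If $X$ has finitely many symplectic leaves, then $HH_i(A)$ and $HH^i(A)$ are finite-dimensional for every quantization $A$ and every $i$. So are $HH_i(A,L)$ and $HH^i(A,L)$ for every holonomic $A^e$-module $L$, in particular for every Harish-Chandra bimodule.*

**Theorem C.** *Suppose $X$ has finitely many symplectic leaves, and let $N$ be a coherent Poisson module.*

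1. *The complexes of $D$-modules induced by the Poisson chain and cochain complexes of $N$ have holonomic cohomology in every degree. The zeroth homology of the first is $M(X,N)$.*
2. *$HP_i(Z,N)$ and $HP^i(Z,N)$ are finite-dimensional for every $i$.*
3. *The same holds with $Z$ replaced by any Poisson subalgebra $Z'$ over which $Z$ is finite.*

Theorems 1.1 and 1.4 of [ES1] follow from the degree-zero homology cases of Theorems C and B. Theorem C also shows that every quasi-lisse vertex algebra $V$ has $\dim HP_1(R_V)<\infty$. This is one of the two finiteness hypotheses of van Ekeren and Heluani [EH].

Etingof and Schedler also conjectured a sharp form of their theorem [ES3], [ES4, §6]. For every symplectic resolution $\rho:\tilde X\to X$ over $\mathbb C$, it predicts $M(X)\cong\rho_*\Omega_{\tilde X}$, where $M(X)=M(X,\mathcal O_X)$. For affine $X$ this implies $\dim HP_0(\mathcal O(X))=\dim H^{\dim X}(\tilde X,\mathbb C)$. Known cases include Slodowy slices in nilpotent cones, hypertoric varieties and symmetric powers of Kleinian singularities [ES4]. Both statements are false in general.

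**Theorem D.** *There is a projective symplectic resolution $\tilde X\to X$ of a normal affine cone of dimension $8$ with $H^8(\tilde X,\mathbb C)=0$ and $HP_0(\mathcal O(X))\neq0$.*

### 1.4 Method

To prove Theorem A, we conjugate a free resolution by a formal family of inner automorphisms with parameters $t_1,\dots,t_m$. The cohomology of the family is then a module over a completed Weyl algebra. Its classical limit is a regular ring, however singular $X$ is. Condition (1) makes this module holonomic, and we then restrict to $t=0$.

The twist is a noncommutative analogue of the Fourier transform used in [BEG]. The device of adjoining $t/\hbar^d$ in §3 comes from [KS, Chapter 7]. The homotopy argument in §6 extends that of [PS, §2.2] to singular schemes. No result of [Lo] is used.

## 2. Standard facts

**(F1)** A complete $k[[\hbar]]$-algebra with Noetherian reduction is Noetherian. Its finitely generated modules are complete and satisfy Nakayama's lemma for $\hbar$.

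**(F2)** The ring $R=k[x_1,\dots,x_m][[t_1,\dots,t_m]]$ is regular, and all its maximal ideals have height $2m$. Hence $\operatorname{ht}\mathfrak P+\dim R/\mathfrak P=2m$ for every prime $\mathfrak P$. A finite module $E$ of dimension at most $m$ therefore has $\operatorname{Ext}^j_R(E,R)=0$ for $j<m$.

Let $D$ be the Weyl algebra on $y_1,\dots,y_m,p_1,\dots,p_m$, with $[p_i,y_j]=\delta_{ij}$. For a finitely generated $D$-module, $\operatorname{Dim}$ denotes the dimension of the characteristic variety. We write $\operatorname{Kos}_i$ for Koszul homology.

**(F3)** [HTT, Theorem D.4.3] Let $E\ne0$ be a finitely generated $D$-module, and let $j$ be least with $\operatorname{Ext}^j_D(E,D)\neq0$. Then
$$\operatorname{Dim}E=\operatorname{Dim}\operatorname{Ext}^j_D(E,D)=2m-j.$$
Moreover $\operatorname{Dim}\operatorname{Ext}^i_D(E,D)\le2m-i$ for all $i$.

**(F4)** (Bernstein; see [HTT, Theorem 3.2.3].) If $E$ is a holonomic $D$-module, then the spaces $\operatorname{Kos}_i(p;E)=\operatorname{Tor}_i^D(D/\sum_j p_jD,E)$ are finite-dimensional.

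**(F5)** Let $C$ be a complex of $k[t_1,\dots,t_m]$-modules such that $t_1,\dots,t_m$ is a regular sequence on each term. The Koszul double complex gives a convergent spectral sequence
$$\operatorname{Kos}_i(t;H^j(C))\Rightarrow H^{j-i}(C/(t)C),\qquad 0\le i\le m.$$

**(F6)** For a complex $C$ of torsion-free modules there are exact sequences
$$0\to H^j(C)/\hbar H^j(C)\to H^j(\bar C)\to\ker\big(\hbar\,|\,H^{j+1}(C)\big)\to0.$$

**Lemma 1.** *Let $C$ be a complex of complete torsion-free $k[[\hbar]]$-modules. If $H^j(\bar C)$ is finite-dimensional, then $H^j(C)$ is finitely generated over $k[[\hbar]]$.*

*Proof.* By (F6), finitely many cocycles $c_1,\dots,c_n$ span $H^j(C)/\hbar H^j(C)$. Any cocycle can be written as $c=\sum\lambda_ic_i+\partial b+\hbar c'$ with $\lambda_i\in k$. Since $C$ is torsion-free, $c'$ is a cocycle. Repeat with $c'$, and sum the resulting series using completeness. ∎

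## 3. Restriction of modules over a completed Weyl algebra

Consider the $k[\hbar]$-algebra with generators $t_1,\dots,t_m,y_1,\dots,y_m$ and relations
$$[t_i,t_j]=[y_i,y_j]=0,\qquad[t_i,y_j]=\hbar^d\delta_{ij}.\tag{2}$$
Let $W$ be its completion at the two-sided ideal generated by $\hbar,t_1,\dots,t_m$. The elements of $W$ are the series $\sum_{n,\alpha}\hbar^nt^\alpha f_{n,\alpha}(y)$ with each $f_{n,\alpha}$ a polynomial. The algebra $W$ is complete and torsion-free, and $\bar W=k[y][[t]]$. By (F1), it is left and right Noetherian.

**Proposition 2.** *Let $\mathcal H$ be a finitely generated left $W$-module such that $\bar{\mathcal H}$ has Krull dimension at most $m$ over $\bar W$. Then $\operatorname{Kos}_i(t;\mathcal H)[\hbar^{-1}]$ is finite-dimensional over $K$ for all $i$.*

*Proof.* Dividing by the torsion preserves the hypothesis and does not change the conclusion. So assume that $\mathcal H$ is torsion-free.

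A resolution of $\mathcal H$ by finite free modules then reduces to a resolution of $\bar{\mathcal H}$. Apply (F6) to its dual. By (F2) and Nakayama's lemma,
$$\operatorname{Ext}^j_W(\mathcal H,W)=0\quad\text{for }j<m.\tag{3}$$

*Step 1: a larger ring.* Put $p_i=\hbar^{-d}t_i$, and let $B\subset W[\hbar^{-1}]$ be the subalgebra generated by $W$ and the $p_i$. The $p_i$ commute, and $[p_i,w]=\partial w/\partial y_i\in W$ for $w\in W$. Thus $B$ is a quotient of an iterated Ore extension of $W$, so it is left and right Noetherian. Clearly $B[\hbar^{-1}]=W[\hbar^{-1}]$.

Consider the right $W$-module $O=W/\sum t_iW=k[y][[\hbar]]$. On $O[\hbar^{-1}]$ we have $f\cdot p_i=-\partial f/\partial y_i$. Hence $O$ is a right $B$-module. Since $\bar O=k[y]\neq0$, we get $\bar B\ne0$.

We have $t_i\in\hbar B$ and $W=k[y]+\hbar W+\sum t_iW$. So $\bar B$ is generated by the $y_i$ and $p_i$, and is a nonzero quotient of the simple algebra $D$. Therefore
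$$\bar B=D,\qquad\bar O=D/\textstyle\sum p_iD.$$

*Step 2: a holonomic reduction.* Let $L=B\mathcal H\subset\mathcal H[\hbar^{-1}]$. This is a finitely generated torsion-free $B$-module. We claim that $\bar L$ is a holonomic $D$-module, possibly zero.

The right $B$-modules $E^i=\operatorname{Ext}^i_B(L,B)$ are finitely generated, and (F6) gives exact sequences
$$0\to E^i/\hbar E^i\to\operatorname{Ext}^i_D(\bar L,D)\to\ker(\hbar\,|\,E^{i+1})\to0.\tag{4}$$
Suppose the claim fails. By (F3), the least $j$ with $\operatorname{Ext}^j_D(\bar L,D)\ne0$ satisfies $j<m$. By (3), $E^j[\hbar^{-1}]=0$. By (4) with $i=j-1$, the module $E^j$ is torsion-free. Hence $E^j=0$.

Now (4) with $i=j$ embeds $\operatorname{Ext}^j_D(\bar L,D)$ in the torsion submodule $T$ of $E^{j+1}$. Since $E^{j+1}/T$ is torsion-free, we have embeddings
$$T/\hbar T\hookrightarrow E^{j+1}/\hbar E^{j+1}\hookrightarrow\operatorname{Ext}^{j+1}_D(\bar L,D).$$
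So $\operatorname{Dim}T/\hbar T\le2m-j-1$.

The module $T$ is finitely generated, so a power of $\hbar$ kills it. Each $\hbar^nT/\hbar^{n+1}T$ is a quotient of $T/\hbar T$. It follows that $\operatorname{Dim}\operatorname{Ext}^j_D(\bar L,D)\le2m-j-1$. This contradicts (F3) and proves the claim.

*Step 3: restriction.* Let $P\to L$ be a resolution by finite free $B$-modules. The terms of $O\otimes_BP$ are finite sums of copies of $O$, so they are complete and torsion-free. The reduction of this complex computes $\operatorname{Tor}^D_*(\bar O,\bar L)$, which is finite-dimensional by Step 2 and (F4). By Lemma 1, each $\operatorname{Tor}_i^B(O,L)$ is finitely generated over $k[[\hbar]]$.

The Koszul complex of left multiplication by the $t_i$ on $W$ is a free resolution of $O$. Therefore
$$\operatorname{Kos}_i(t;\mathcal H)[\hbar^{-1}]=\operatorname{Tor}_i^{W[\hbar^{-1}]}\big(O[\hbar^{-1}],\mathcal H[\hbar^{-1}]\big)=\operatorname{Tor}_i^B(O,L)[\hbar^{-1}],$$
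which is finite-dimensional. ∎

## 4. A dimension estimate for Hamiltonian flows

Put $\xi_i=\{z_i,-\}$ and define
$$s=e^{t_1\xi_1}\cdots e^{t_m\xi_m},\qquad\beta_i=e^{t_1\xi_1}\cdots e^{t_{i-1}\xi_{i-1}}(z_i).$$
Then $s$ is a $k[[t]]$-linear Poisson automorphism of $Z[[t]]$, and
$$\partial_{t_i}s(f)=\{\beta_i,s(f)\}\qquad(f\in Z).\tag{5}$$

**Proposition 3.** *Let $I,J\subset Z$ be ideals whose zero sets satisfy*
$$\dim(V(I)\cap X_r)+\dim(V(J)\cap X_r)\le r\quad\text{for all }r.\tag{6}$$
*Then the ring $Z[[t]]/(s(I),J)$ has dimension at most $m$.*

*Proof.* Present $Z[[t]]$ as a quotient of $R=k[x][[t]]$ by $x_i\mapsto z_i$. Let $\mathfrak P\subset R$ be a prime containing the preimage of $(s(I),J)$. Let $h$ be its height and $\kappa$ the fraction field of $R/\mathfrak P$. By (F2), it suffices to show that $h\ge m$.

Lift each $\beta_i$ and each $s(z_i)$ to an element of $R$ congruent to $x_i$ modulo $(t)$. Let $U$ and $U'$ be the Jacobian matrices of these two families with respect to $x$. Both are the identity modulo $(t)$, so both are invertible over $R$. The chain rule and (5) give the following identities over $Z[[t]]$:
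$$s(\pi)=U'\pi\,U'^{\mathsf T},\qquad\big(\partial_{t_i}s(z_j)\big)_{i,j}=U\pi\,U'^{\mathsf T}.\tag{7}$$

Let $u:Z[[t]]\to\kappa$ be the natural map. Let $\mathfrak p\supset J$ and $\mathfrak p'\supset I$ be the kernels of $u|_Z$ and $u\circ s|_Z$. By the first identity in (7), the matrices $u(\pi)$ and $u(s(\pi))$ have the same rank $r$. So $\mathfrak p$ and $\mathfrak p'$ are points of the same $X_r$, and (6) gives
$$\dim Z/\mathfrak p+\dim Z/\mathfrak p'\le r.\tag{8}$$

Let $\Theta$ be the $\kappa$-space of derivations $R\to\kappa$ that kill $\mathfrak P$ and have the form
$$\theta=\sum\lambda_i\partial_{x_i}+\sum\nu_i\partial_{t_i},\qquad\lambda_i,\nu_i\in\kappa.$$
Since $R$ is regular, $\mathfrak PR_{\mathfrak P}$ is generated by $h$ elements. Hence $\dim\Theta\ge2m-h$.

Each $\theta\in\Theta$ factors through $R/\mathfrak P$. We therefore have a linear map
$$\Theta\to\operatorname{Der}_k(Z/\mathfrak p,\kappa)\oplus\operatorname{Der}_k(Z/\mathfrak p',\kappa),\qquad\theta\mapsto(\theta|_Z,\ \theta\circ s|_Z).$$
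In characteristic zero, the dimension of the target is the left side of (8), so it is at most $r$.

An element of the kernel has $\lambda=0$ and $\sum_i\nu_i\,u(\partial_{t_i}s(z_j))=0$ for all $j$. By the second identity in (7), this linear system has rank $r$. So the kernel has dimension at most $m-r$. Thus $2m-h\le\dim\Theta\le m$, as required. ∎

## 5. Proofs of Theorems A and B

### 5.1 The twisted complex

Let $\mathcal A$ be as in the definition of a formal quantization.

**Proposition 4.** *Let $I,J\subset Z$ satisfy (6). Let $\mathcal N$ be a complete torsion-free left $\mathcal A$-module such that $\bar{\mathcal N}$ is finite over $Z$ and killed by $J$. For $j\in\mathbb Z$, let $\Phi_j$ be an $n_{j+1}\times n_j$ matrix over $\mathcal A$, with $\Phi_{j+1}\Phi_j=0$. Assume that for each $f\in I$ there are matrices $h_j$ over $A_0$ such that*
$$f\cdot\mathrm{Id}=\bar\Phi_{j-1}h_j+h_{j+1}\bar\Phi_j\quad\text{for all }j.\tag{9}$$
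*Then the complex $C=(\mathcal N^{n_j},\Phi_j)$ has $\dim_KH^j(C)[\hbar^{-1}]<\infty$ for all $j$.*

*Proof.* The operators $\delta_i=\hbar^{-d}\operatorname{ad}\tilde z_i$ are derivations of $\mathcal A$. Put
$$\sigma=e^{t_1\delta_1}\cdots e^{t_m\delta_m},\qquad g=e^{t_1\tilde z_1/\hbar^d}\cdots e^{t_m\tilde z_m/\hbar^d}\in\mathcal A[\hbar^{-1}][[t]].$$
Then $\sigma$ is an automorphism of $\mathcal A[[t]]$, and $\sigma(a)=gag^{-1}$. Its reduction $\bar\sigma$ restricts to $s$ on $Z[[t]]$. Define
$$C^\sigma=\big(\mathcal N[[t]]^{n_j},\ \sigma(\Phi_j)\big).$$
This complex satisfies $C^\sigma/(t)C^\sigma=C$.

*The action of $W$.* On $\mathcal N[\hbar^{-1}][[t]]$ define the operators
$$y_i=g\circ(-\hbar^d\partial_{t_i})\circ g^{-1}.$$
Together with multiplication by the $t_i$, they satisfy (2). They commute with $\sigma(\Phi_j)=g\Phi_jg^{-1}$, because $\Phi_j$ does not depend on $t$. Differentiating $g$ gives
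$$y_i=b_i-\hbar^d\partial_{t_i},\qquad b_i=e^{t_1\delta_1}\cdots e^{t_{i-1}\delta_{i-1}}(\tilde z_i)\in\mathcal A[[t]].$$
Since $d\ge1$, the $y_i$ preserve $\mathcal N[[t]]$ and each $(t,\hbar)^n\mathcal N[[t]]$. The module $\mathcal N[[t]]$ is $(t,\hbar)$-adically complete, and the differentials are continuous. So $C^\sigma$ is a complex of $W$-modules.

On $\mathcal N[[t]]/(t,\hbar)=\bar{\mathcal N}$, the operator $y_i$ acts as $z_i$. This quotient is therefore finite over $k[y]$. By successive approximation, lifts of its generators generate $\mathcal N[[t]]$ over $W$. Hence each $\mathcal H^j=H^j(C^\sigma)$ is a finitely generated $W$-module.

*Its support.* The reduction $\bar C^\sigma$ is a complex of finite $Z[[t]]$-modules. The ring $\bar W$ acts on it through the homomorphism
$$k[y][[t]]\to Z[[t]],\qquad y_i\mapsto\bar b_i=\beta_i.$$
This homomorphism is surjective, since it is surjective modulo $(t)$.

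The ideal $J$ kills $\bar C^\sigma$. Applying $\bar\sigma$ to (9) shows that $s(I)$ kills its cohomology. By Proposition 3, $H^j(\bar C^\sigma)$ has dimension at most $m$ over $\bar W$. By (F6), so does $\mathcal H^j/\hbar\mathcal H^j$.

Proposition 2 now shows that all the spaces $\operatorname{Kos}_i(t;\mathcal H^j)[\hbar^{-1}]$ are finite-dimensional. Apply (F5) to $C^\sigma$ and invert $\hbar$. ∎

### 5.2 Theorem A in the formal case

Choose lattices $\mathcal M\subset M$ and $\mathcal N\subset N$. Put $I=\operatorname{Ann}_Z\bar{\mathcal M}$ and $J=\operatorname{Ann}_Z\bar{\mathcal N}$, so that (1) becomes (6). By (F1), $\mathcal N$ is complete and $\mathcal M$ has a resolution $P$ by finite free modules, possibly of infinite length.

Put $Q=\operatorname{Hom}_{\mathcal A}(P,\mathcal A)$ for Ext, and $Q=P$ for Tor. In both cases $Q$ is a complex of finite free right modules. We index it cohomologically and write its differentials as matrices $\Phi_j$. The groups in Theorem A are the $H^j(C)[\hbar^{-1}]$, where
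$$C=Q\otimes_{\mathcal A}\mathcal N=(\mathcal N^{n_j},\Phi_j).$$

Since $\mathcal M$ is torsion-free, $\bar P$ is a free resolution of $\bar{\mathcal M}$. Multiplication by $f\in I$ on $\bar P$ lifts the zero endomorphism of $\bar{\mathcal M}$, so it is null-homotopic. The same then holds on the dual complex. This gives (9), and Proposition 4 applies. ∎

### 5.3 Theorem A in the filtered case

Let $A_\hbar=\bigoplus_iF_iA\,\hbar^i$ be the Rees algebra, which is Noetherian. Let $M_\hbar,N_\hbar$ be the Rees modules of good filtrations. Resolve $M_\hbar$ by finite graded free modules, and form $Q$ and $C=Q\otimes_{A_\hbar}N_\hbar$ as in §5.2. The same argument gives (9), with $I$ and $J$ the annihilators of $\operatorname{gr}M$ and $\operatorname{gr}N$.

The $\hbar$-adic completion of $A_\hbar$ defines a formal quantization. So Proposition 4 applies to the termwise completion $\hat C$, and $H^j(\hat C)[\hbar^{-1}]$ is finite-dimensional over $K$.

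Multiplication by $\hbar-1$ is injective on graded $k[\hbar]$-modules, so setting $\hbar=1$ is exact on them. It also kills $\hbar$-torsion modules. The groups in Theorem A are therefore the quotients $G/(\hbar-1)G$, where $G=H^j(C)/\text{torsion}$.

A torsion-free graded $k[\hbar]$-module that is bounded below is free. This applies to $G$ and to $C^j/\ker\Phi_j$. Hence both $\ker\Phi_j\twoheadrightarrow G$ and $\ker\Phi_j\hookrightarrow C^j$ split. So $G$, placed in degree $j$, is a direct summand of the complex $C$ over $k[\hbar]$.

Its completion $\hat G$ is then a direct summand of $H^j(\hat C)$. Thus $G$ has finite rank, and $G/(\hbar-1)G$ is finite-dimensional. ∎

### 5.4 Theorem B

The algebra $A^e$ is a quantization of $X\times X$, with the bracket negated on the second factor. As a left or right $A^e$-module, $A$ has associated variety equal to the diagonal $\Delta$.

The bracket has rank $2r$ at $(x,x)$ exactly when $x\in X_r$. Hence
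$$2\dim\big(\Delta\cap(X\times X)_{2r}\big)=2\dim X_r\le2r.$$
So every finitely generated bimodule with associated variety in $\Delta$ is holonomic. This includes $A$ and all Harish-Chandra bimodules. Now apply Theorem A to $A^e$, with $M=A$ and $N=L$. ∎

## 6. Proof of Theorem C

Let $\Omega^\bullet$ be the exterior algebra of the Kähler differentials of $Z$. Let $(C,\partial)$ be either the Poisson chain complex $N\otimes_Z\Omega^\bullet$ or the Poisson cochain complex $\operatorname{Hom}_Z(\Omega^\bullet,N)$, indexed cohomologically. Its terms are finite $Z$-modules. The differentials are given by the usual Chevalley–Eilenberg formulas:
$$\partial(n\,df_1\cdots df_q)=\sum_i(-1)^i\{f_i,n\}\,df_1\cdots\widehat{df_i}\cdots df_q+\cdots,$$
$$(\partial c)(f_0,\dots,f_q)=\sum_i(-1)^i\{f_i,c(f_0,\dots,\widehat{f_i},\dots,f_q)\}+\cdots.$$
The omitted terms involve the brackets $\{f_i,f_j\}$ and are $Z$-linear in $n$ and in $c$, respectively.

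For $f\in Z$, put $\iota_f=[\partial,f]$. On chains this is contraction with $\{f,-\}$. On cochains it is minus the exterior product with $\{f,-\}$. In both cases it is $Z$-linear.

For $g\in Z$, let $h_g$ be exterior product with $dg$ on chains, and minus contraction with $dg$ on cochains. Then
$$\iota_fh_g+h_g\iota_f=\{f,g\}.\tag{10}$$

**Part 1.** Conjugate $\partial$ and $-\partial/\partial p_i$ by $\exp(\sum p_iz_i)$ on $C[[p]]$. This gives
$$\partial_p=\partial-\sum_ip_i\iota_{z_i},\qquad y_i=z_i-\partial/\partial p_i.$$
These operators preserve $C[p]$ and make $(C[p],\partial_p)$ a complex of left $D$-modules.

Embed $X$ in $\mathbb A^m$ by the $z_i$. Under the anti-isomorphism $y_i\mapsto x_i$, $p_i\mapsto-\partial_{x_i}$, our complex is the induced complex $C\otimes_{\mathcal O(\mathbb A^m)}D(\mathbb A^m)$ of right modules. For chains,
$$-\partial_p(n\,df)=\{f,n\}\otimes1+\sum_i\{f,z_i\}n\otimes\partial_{x_i}.$$
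These elements are the defining relations of $M(X,N)$ in [ES1]. So the zeroth homology is $M(X,N)$.

Let $F_nC^j[p]$ consist of the polynomials of degree at most $n+j$ in $p$. These filtrations are good for the order filtration of $D$, and $\partial_p$ preserves them. The associated graded complex is $C[p]$ with the $Z[p]$-linear differential $-\sum p_i\iota_{z_i}$.

By (10), its cohomology is killed by $\sum_ip_i\{z_i,z_l\}$ for every $l$. It is therefore supported on
$$\{(x,p):x\in X,\ p\in\ker\pi(x)\}.$$
Over $X_r$ this set has dimension $\dim X_r+m-r\le m$. For the induced good filtration, $\operatorname{gr}H^j(C[p])$ is a subquotient of $H^j(\operatorname{gr}C[p])$. So $H^j(C[p])$ is holonomic.

**Part 2.** We have $C=C[p]/(p)C[p]$. Apply (F5) with $p$ in place of $t$, and then (F4).

**Part 3.** The algebra $Z'$ is finitely generated by the Artin–Tate lemma, and $N$ is finite over it. So it suffices to show that $X'=\operatorname{Spec}Z'$ has finitely many leaves.

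Let $q:X\to X'$ be the finite surjection. Let $\Sigma$ be an irreducible component of $q^{-1}(\bigcup_{i\le r}X'_i)$. We must show that $\dim\Sigma\le r$.

This preimage is cut out by the determinants $\det(\{f_a,g_b\})$ of size $r+1$, with $f_a,g_b\in Z'$. The ideal they generate is stable under $\xi_f=\{f,-\}$ for $f\in Z'$. In characteristic zero, a derivation preserving an ideal preserves its minimal primes [Se]. So these $\xi_f$ are tangent to $\Sigma$.

Let $x$ be a general point of $\Sigma$, and let $S$ be its leaf. Then $T_x\Sigma\subset T_xS$, and $dq$ is injective on $T_x\Sigma$. Hence the covectors $df|_{T_xS}$ with $f\in Z'$ span a space of dimension at least $\dim\Sigma$. Since $S$ is symplectic, so do the vectors $\xi_f(x)$. These vectors lie in $T_x\Sigma$, so the same holds for their images under $dq$. Those images span a space whose dimension is the rank of the bracket at $q(x)$, which is at most $r$. ∎

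To recover the relative statement of [ES1, Theorem 1.1], let $Z'$ be the Poisson subalgebra generated by the image of $\mathcal O_Y$. The Jacobi identity and the relation $\{fg,n\}=\{f,gn\}+\{g,fn\}$ give $HP_0(Z',N)=N/\{\mathcal O_Y,N\}$.

## 7. Proof of Theorem D

We resolve the affine closure of the double cover of the regular nilpotent orbit of $\mathfrak{sp}_4$. This type of construction is known from the theory of orbit covers [Na]. We verify the properties we need directly.

Let $G=Sp_4(\mathbb C)$. Let $P$ be the stabilizer of a line $\ell_0\subset\mathbb C^4$, so that $G/P=\mathbb P^3$. The group $P$ acts on the symplectic plane $U=\ell_0^\perp/\ell_0$. The nilradical $\mathfrak n$ of $\mathfrak p$ has dimension $3$, and $\mathfrak p/\mathfrak n=\mathfrak{gl}_1\oplus\mathfrak{sp}(U)$. The quadratic moment map $\mu:U\to\mathfrak{sp}(U)$ is finite, and its image is the nilpotent cone of $\mathfrak{sp}(U)$.

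Let $\tilde X$ be the Hamiltonian reduction of $T^*G\times U$ by the free action of $P$. Identifying $\mathfrak g^*$ with $\mathfrak g$, we have
$$\tilde X=G\times_P\{(v,x)\in U\times\mathfrak p:\ x\bmod\mathfrak n=(0,\mu(v))\}.$$
This is a smooth symplectic variety of dimension $8$. It is a locally trivial bundle over $\mathbb P^3$ with fibre $\mathbb C^5$. Hence
$$H^8(\tilde X,\mathbb C)=H^8(\mathbb P^3,\mathbb C)=0.$$

*The resolution.* The map $\tilde X\to\mathfrak g$ given by $[g,v,x]\mapsto\operatorname{Ad}(g)x$ is projective. Indeed, it is the finite map $\tilde X\to G\times_P\mathfrak p$ followed by the projective map $G\times_P\mathfrak p\to\mathfrak g$.

Every nilpotent element of $\mathfrak g$ is conjugate to an element of $\mathfrak p$, whose Levi component is then nilpotent. So the image is the nilpotent cone of $\mathfrak g$. This has dimension $8$, so the map is generically finite. Its Stein factorization gives a projective birational morphism
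$$\rho:\tilde X\to X=\operatorname{Spec}R,\qquad R=\Gamma(\tilde X,\mathcal O),$$
with $X$ normal. Thus $\rho$ is a symplectic resolution.

*A Poisson trace.* The action $\lambda\cdot[g,v,x]=[g,\lambda v,\lambda^2x]$ of $\mathbb C^\times$ scales the symplectic form by $\lambda^2$. Locally over $\mathbb P^3$, functions on $\tilde X$ are polynomials in two fibre coordinates of weight $1$ and three of weight $2$. Therefore
$$R=\bigoplus_{i\ge0}R_i,\qquad\{R_i,R_j\}\subset R_{i+j-2},\qquad R_0=\mathbb C,\qquad R_1=H^0\big(\mathbb P^3,(\ell^\perp/\ell)^*\big),$$
where $\ell=\mathcal O(-1)$ is the tautological line bundle.

A section of $\ell^\perp$ is a constant vector orthogonal to every line, so $H^0(\ell^\perp)=0$. Also $H^1(\ell)=0$. Hence $\ell^\perp/\ell$ has no nonzero sections. This bundle is self-dual, so $R_1=0$.

The degree-zero part of $\{R,R\}$ is therefore $\{R_0,R_2\}+\{R_1,R_1\}=0$. So $1\notin\{R,R\}$, and $HP_0(R)\ne0$. ∎
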